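\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\DD}{\mathbb D}
\newcommand{\MM}{\mathbb M}
\newcommand{\PP}{\mathbf P}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dt}{dim\,tot}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Characteristic cycles and the Milnor formula\\
in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the characteristic cycle of a constructible $\ell$-adic
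complex on a regular scheme over a discrete valuation ring of mixed
characteristic. It is a cycle with $\ell$-adic coefficients supported on
the singular support. We prove that it is compatible with projective direct
image and with transversal pull-back, and that it satisfies the Milnor
formula for vanishing cycles. This implies a conductor formula for an
arbitrary constructible complex.
\end{abstract}

Over a perfect field, the multiplicities of the characteristic cycle
\cite{CC} along the singular support \cite{Be} are determined by the
vanishing cycles of functions. For a regular scheme $X$ of dimension $n$ over
a trait $S$ of mixed characteristic, a cotangent bundle is defined along the
closed fiber in \cite{Mi}. Ooe and Takeuchi \cite{OT} recently proved that the
singular support exists there and has dimension at most $n$. The definition
of the multiplicities in \cite{CC} does not carry over, because vanishing
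cycles are available only for the structure morphism $X\to S$.

We define in Theorem \ref{thmCC} an $n$-cycle $CC\cF$ on the singular support
for every constructible complex $\cF$ on $X$. We prove the formulas
$CCf_*\cF=f_!CC\cF$ and $CCh^*\cF=h^!CC\cF$ in Theorem \ref{thmfun}. The main
result is the Milnor formula
\[
-\dt R\Gamma(Z,\phi\cF)=(CC\cF,d\pi)_Z
\]
in Theorem \ref{thmMil}. Here $\pi$ is a uniformizer and $Z$ is an isolated
characteristic point or, more generally, a proper connected component of the
characteristic locus. There is no assumption on the rank, on the
ramification or on the singularities of the closed fiber. The conductor
formula, Corollary \ref{corcond}, is the global case. Over a field, we recover
the cycle of \cite{CC} (Corollary \ref{corcomp}).

The multiplicities lie in the coefficient ring of $\cF$. For $\ell$-adic
complexes, the Milnor formula thus determines the total dimension; for torsion
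coefficients, it is a congruence. The multiplicities of the horizontal
components are the classical integers. We do not prove that those of the
components in the closed fiber are rational.

The following cases were known in mixed characteristic. For the constant
sheaf, the Milnor formula was conjectured by Deligne \cite{De} and proved by
Beraldo and Pippi \cite{BP}. The conductor formula for the constant sheaf was
conjectured by Bloch. It was proved for relative curves \cite{Bl}, for a
normal crossing closed fiber \cite{KS1} and for hypersurfaces \cite{BP}. For
general sheaves, Kato and Saito \cite{KS2} express the conductor by the Swan
class, which is a class of $0$-cycles on the boundary. A characteristic cycle
with a conductor formula was defined by Ooe \cite{Oo} for sheaves of rank one
on arithmetic surfaces. We do not compare our cycle with this one.

We outline the proof. In \cite{Ex}, the compatibility with smooth pull-back is
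deduced from the Milnor formula by an external product and the Thom--Sebastiani
formula. We proceed in the opposite direction. Following Kashiwara and Schapira
\cite{KSc}, and Saito, Xiong and Yang \cite{SXY} in positive characteristic, we
define $CC\cF$ as a microlocal trace of the identity. Their construction uses
the complex $\cF\boxtimes\DD\cF$ on $X\times X$, and this product does not exist
here. We pull back the second factor to an alteration $Y$ on which it becomes
unipotent. It then extends to the germ along $Y$ of a smooth $X$-scheme $Q$,
and the pair $(Q,Y)$ replaces $(X\times X,X)$. The independence of the choices
follows by exchanging the two factors (Proposition \ref{prsym}). The exchange
rests on a Thom--Sebastiani type identity for a bilinear form (Proposition
\ref{prKn}). The classes obtained live on the singular support, which we make
into a scheme over $S$ using theorems of Witaszek (Proposition \ref{prsch}).

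Several tools have earlier forms. The functor $\Phi_w$ of Section \ref{sloc}
is a variant of the cone used for the non-acyclicity classes of Yang and Zhao
\cite{YZ}, and of the inertia invariant vanishing cycles in \cite{TV},
\cite{BP}. Localizing a class by a linear function is the idea of cosection
localization \cite{KL}. Proposition \ref{prKn} is a form of Kn\"orrer
periodicity or dimensional reduction; cf.\ \cite{Ki}.

\medskip
Throughout, $\cO_K$ is a complete discrete valuation ring of characteristic
$(0,p)$ with algebraically closed residue field $k$. We set
$S={\rm Spec}\,\cO_K$, with closed point $s$. Schemes are quasi-projective over
$S$, not necessarily flat, and $\dim V=\max(\dim V_K+1,\dim V_k)$. The letter
$X$ denotes a regular scheme of pure dimension $n$.

Let $\Lambda$ be a finite local ring with residue field $\mathbf F$ of
characteristic $\ell\ne p$, and let $D(V)=D_{\rm ctf}(V,\Lambda)$. All functors
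are derived, and fibers are formed in stable $\infty$-categories. We write
$\tw m=(m)[2m]$. The dualizing complex $\omega_V$ is normalized by
$\omega_S=\Lambda\tw1$, so that $\omega_X=\Lambda\tw n$ by absolute purity
\cite[XVI]{ILO}. We set $\DD=\sHom(-,\omega_V)$ and
$H_{2m}(V)=H^0(V,\omega_V\tw{-m})$. If $\dim V\leqq m$, this is the group of
$m$-cycles with coefficients in $\Lambda$.

\section{Cotangent bundles and singular supports}\label{scot}

Let $T^*X$ denote the disjoint union of the cotangent bundle of $X_K$, of rank
$n-1$, and of the Frobenius--Witt cotangent bundle on $X_k$, of rank $n$
\cite{Mi}. On the geometric fibers of the latter, we twist the scalar
multiplication by Frobenius, and we write $dg$ for the Frobenius--Witt
differential of a function $g$. For a closed immersion $Y\to Q$ of regular
schemes and a smooth morphism $Q\to X$, we then have exact sequences
\[
0\to T^*_YQ\to T^*Q\to T^*Y\to0,\qquad
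0\to T^*X\to T^*Q\to T^*(Q/X)\to0
\]
on all geometric fibers \cite{FW}, \cite{Mi}. The conormal bundle $T^*_YQ$ and
the relative cotangent bundle $T^*(Q/X)$ are ordinary vector bundles on $Y$ and
$Q$. The map $T^*_YQ\to T^*Q$ is a linear morphism on the generic fiber. On the
closed fiber it is the Frobenius followed by a linear morphism.

Factor a morphism $h\colon Y\to X$ of regular schemes through such a $Q$, and
let $T^*_YX$ be the kernel of $T^*_YQ\to T^*(Q/X)|_Y$. This scheme depends only
on the cotangent complex of $h$ and is functorial in $Y$ and $X$. The exact
sequences define a map
\[
\xi\colon T^*_YX\to T^*X,
\]
which identifies each geometric fiber with the kernel of $dh$.

\begin{df}
A subset $C\subset T^*X$ is {\em admissible} if $C=\xi(T)$ for a reduced closed
conical subscheme $T\subset T^*_YX$, where $Y$ is regular and projective over
$X$, possibly disconnected.
\end{df}

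\begin{pr}\label{prsch}
Let $\bar T$ be the spectrum over $X$ of the algebra of functions on $T$ that
are constant on the geometric fibers of $\xi$. Then $\bar T$ is of finite type.
The morphism $T\to\bar T$ is proper and surjective, and its geometric fibers
are those of $\xi\colon T\to C$.
\end{pr}

\begin{proof}
Let $\hat T$ be the closure of $T$ in the projective completion of $T^*_YQ$.
The map $\xi$ extends to morphisms from $\hat T_K$ and $(\hat T_k)_{\rm red}$ to
the projective completions of the two parts of $T^*X$. They pull back $\cO(1)$
to $\cO(1)$ and to $\cO(p)$ respectively. By \cite[Theorem 1.2]{W2}, a line
bundle on a proper scheme over an excellent base is relatively semi-ample if it
is so in characteristic $0$ and on each fiber of positive characteristic. Hence
$\cO(1)$ on $\hat T$ is semi-ample over $X$. Removing the hyperplane at infinity
from the associated contraction, we obtain a proper surjection $T\to T_1$, where
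$T_1$ is the spectrum over $X$ of the algebra of functions on $T$. Its geometric
fibers are the connected components of those of $\xi$.

Let $R\subset T\times_XT$ be the set of pairs with the same image in $T^*X$. Take
a projective surjection $Y'\to Y\times_XY$ with $Y'$ regular. The two pull-backs
of $T$ to $Y'$ are closed in $T^*_{Y'}X$, and $R$ is the image of their
intersection. Thus $R$ is closed and is proper over $T$. Its reduced image $R_1$
in $T_1\times_XT_1$ is therefore a finite set-theoretic equivalence relation.

The geometric quotient by $R_1$ exists on the generic fiber, since
$T_{1,K}\to T^*X_K$ is finite and invariant \cite[Lemma 17]{Ko}. By
\cite[Theorem 1.4]{W1}, the quotient by a finite set-theoretic equivalence
relation exists as a separated algebraic space of finite type over an excellent
base, provided that it exists in characteristic $0$. The quotient $T_1/R_1$ is
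affine over $X$ by Chevalley's theorem. Hence it is $\bar T$.
\end{proof}

If $T'$ has the same image as $T$, then $\bar T\to\overline{T\amalg T'}$ is a
finite universal homeomorphism. Such morphisms change neither the \'etale
sheaves nor the groups $H_{2m}$. We ignore them and regard $C$ as the scheme
$\bar T$. In this sense, an inclusion of admissible subsets is a closed
immersion. Likewise, a map $V\to C$ over $X$ is a morphism if its composition
with a proper surjection $V'\to V$ comes from a morphism to some $T^*_YX$: one
replaces $V$ by the image of $V'\to V\times_XC$.

Every closed conical subset of the closed fiber of $T^*X$ is admissible. Indeed,
if $Y\to X_k$ is a projective surjection from a smooth $k$-scheme composed with
the Frobenius, then $dh=0$. If $Z\subset X$ is an integral closed subscheme flat
over $S$, the conormal variety of $Z_K$ is the generic fiber of an irreducible
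admissible subset of dimension $n$, which we call its closure. It is obtained
by taking for $Y$ an alteration of $Z$.

\begin{df}
Let $C\subset T^*X$ be a conical subset. A morphism $h\colon W\to X$ of regular
schemes is {\em $C$-transversal} at a geometric point $z$ if $dh$ kills no
non-zero element of $C_{h(z)}$. A bounded constructible complex $\cF$ is
{\em micro-supported} on $C$ if $C$ contains the $0$-section over the support of
$\cF$ and if, for all such $h$ and $z$, the canonical morphism
\begin{equation}\label{eqc}
h^*\cF\otimes h^!\Lambda\to h^!\cF
\end{equation}
is an isomorphism on a neighborhood of $z$.
\end{df}

Let $\cF\in D(X)$. The cone of (\ref{eqc}) commutes with tensor product by a
finite $\Lambda$-module $M$. Hence $\cF$ is micro-supported on $C$ if and only if
$\cF\otimes\mathbf F$ is, and then so is $\cF\otimes M$. The same holds for
$\DD\cF$, since (\ref{eqc}) is an isomorphism exactly when the pairing
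$h^*\cF\otimes h^*\DD\cF\to h^*\omega_X$ is perfect. The pull-back of $\cF$ by a
smooth morphism is micro-supported on the pull-back of $C$. Its direct image by
a closed immersion $X\to X'$ is micro-supported on the inverse image of $C$ in
$T^*X'|_X$; see \cite[Proposition 3.1.3]{Mi}.

\begin{thm}[{\cite{Be}, \cite{OT}}]\label{thmSS}
Every $\cF\in D(X)$ is micro-supported on an admissible subset of dimension at
most $n$.
\end{thm}

\begin{proof}
We may assume $\Lambda=\mathbf F$. By \cite[Theorems A and B]{OT}, there is a
smallest closed conical subset $SS\cF$ of the closed fiber of $T^*X$ satisfying
the condition at the points of characteristic $p$, and $\dim SS\cF\leqq n$. By
\cite[Theorem 1.3]{Be} and \cite[Proposition 8.13]{CC}, the singular support of
$\cF|_{X_K}$ satisfies the condition at the other points. Since $K$ has
characteristic $0$, it is a finite union of conormal varieties. We take the
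union of their closures and of $SS\cF$.
\end{proof}

\section{Localization by a function}\label{sloc}

Let $w$ be a function on a scheme $M$, with zero locus $i\colon H\to M$ and
complement $j$. Using the Kummer class $(w)\in H^1(M-H,\Lambda(1))$, we set
\[
\Phi_w\cK={\rm fiber}\bigl((1,(w))\colon
i^*\cK\oplus i^*\cK(-1)[-1]\to i^*j_*j^*\cK\bigr).
\]
This is the cone of the cup-product $i^*\cK\tw{-1}\to i^!\cK$ with the class of
$w$. The canonical morphism $i^!\cK\to i^*\cK$ factors as
\begin{equation}\label{eqfac}
i^!\cK\to\Phi_w\cK\to i^*\cK.
\end{equation}
The functor $\Phi_w$ and (\ref{eqfac}) commute with proper direct image and with
smooth pull-back. For an arbitrary pull-back, there is a base change morphism
compatible with (\ref{eqfac}). Since $-1$ has roots of every $\ell$-power order
in $\cO_K$, we may identify $\Phi_{-w}$ with $\Phi_w$. When $w$ is a function on
a scheme over $M$, we omit the pull-back of $\cK$ from the notation.

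\begin{lm}\label{lmvan}
Let $\cK$ be micro-supported on $C\subset T^*M$, with $M$ regular. Let
$h\colon W\to M$ be $C$-transversal at $z$ and let $w$ be a function on $W$
vanishing at $z$. If $dw(z)\notin dh(C)$, then $(\Phi_wh^*\cK)_z=0$.
\end{lm}

\begin{proof}
We may assume that $h(z)$ is in the support of $\cK$. Then $dw(z)\neq0$, so $H$ is
regular at $z$, and $H\to M$ is $C$-transversal at $z$. Thus (\ref{eqc}) is an
isomorphism for $W\to M$ and for $H\to M$. By transitivity, it is an isomorphism
for $H\to W$ and $h^*\cK$.
\end{proof}

A {\em germ} along a subscheme $Z\subset M$ is a section over $Z$ of the inverse
image of the \'etale stack of $\infty$-categories $U\mapsto D^b_c(U,\Lambda)$.
Locally on $Z$, it is a complex on an \'etale neighborhood. The stalk of this
stack at $z$ is $D^b_c(M_{(z)},\Lambda)$. For complexes of a fixed amplitude the
stack is truncated, so equivalences can be checked on stalks. Every \'etale local
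operation applies to germs, and the restriction of a germ to a scheme over $Z$ is
an ordinary complex. For example, $\Phi_w\cK|_Z$ is defined for a germ $\cK$ if
$w$ vanishes on $Z$.

Let $\iota\colon M_1\to M$ be a closed immersion of regular schemes of codimension
$c$, with normal bundle $N$. Suppose that $M_1$ is the zero scheme of a section
$w$ of a vector bundle $\mathcal V$, whose rank may exceed $c$. We regard $w$ as a
linear function on the total space $V$ of the dual bundle. Let $g$ be a function
on $M$ vanishing on a closed subset $Z\subset M_1$. We have morphisms
\[
V_Z\overset q\longrightarrow N^*_Z\overset\rho\longrightarrow Z,
\qquad q(v)=dw(v).
\]
As $q$ is a surjection of vector bundles, $q_*q^*$ is the identity. For a germ
$\cK$ along $Z$, set
\[
A=(\Phi_g\iota^*\cK)|_Z,\qquad B=q_*\bigl((\Phi_{g+w}\cK)|_{V_Z}\bigr).
\]
The Gysin morphism and the restriction
$\iota_*\iota^*\cK\tw{-c}\to\cK\to\iota_*\iota^*\cK$ induce
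$\rho^*A\tw{-c}\to B\to\rho^*A$. If the support of $B$ is proper over $Z$, we
obtain
\begin{equation}\label{eqab}
A\tw{-c}\overset\alpha\longrightarrow\rho_*B=\rho_!B
\overset\beta\longrightarrow A\tw{-c}.
\end{equation}

\begin{pr}\label{prKn}
Assume that $\cK$ is micro-supported on $C$, that $\iota$ is $C$-transversal along
$Z$, and that $T=\{\nu\in N^*_Z\mid dg+\nu\in C\}$ is closed and proper over $Z$.
Then $B$ is supported on $T$ and $\beta\alpha=(-1)^c$.
\end{pr}

\begin{proof}
The first assertion follows from Lemma \ref{lmvan}. The composition
$\rho^*A\tw{-c}\to\rho^*A$ is the multiplication by $c_c(N)$, by the
self-intersection formula. The morphism $\rho_!\rho^*A\to\rho_*\rho^*A$ is the
multiplication by $c_c(N^*)$. Hence, whenever (\ref{eqab}) is defined, we have
\begin{equation}\label{eqEu}
c_c(N^*)\cdot\beta\alpha=c_c(N).
\end{equation}

To cancel the Chern class, we deform $M$. Let $\lambda$ be a coordinate on
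$\PP^m$. Blow up $M\times\PP^m$ along $M_1\times\{\lambda=0\}$, and let $M'$ be the
complement of the proper transform of $\{\lambda=0\}$. The scheme $M'$ is regular.
The section $w/\lambda$ of $\mathcal V(-1)$ has zero scheme $M_1\times\PP^m$, with
normal bundle $N(-1)$. Pull back $g$ and $\cK$ by $h\colon M'\to M$, and form $A'$
and $B'$ along $Z\times\PP^m$. Then $A'=A\boxtimes\Lambda$.

The morphism $h$ is $C$-transversal along $Z\times\PP^m$, since $\iota$ is.
Suppose that $\zeta\in C$ and $\nu'\in N^*(1)$ satisfy $dh(\zeta)=dg+\nu'$.
Restricting to $M_1\times\PP^m$, we see that $\zeta=dg+\nu$ with $\nu\in T$, and
then $\nu'=\lambda\nu$. By Lemma \ref{lmvan}, $B'$ is supported on the image of
$T\times\PP^m$, which is proper over $Z\times\PP^m$. Thus $\beta'\alpha'$ is
defined, and (\ref{eqEu}) gives
\[
c_c(N^*(1))\cdot\bigl(\beta'\alpha'-(-1)^c\bigr)=0.
\]
Let $x$ be the hyperplane class. The second factor belongs to
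$\bigoplus_{i\leqq m}\Hom(A,A\tw{-i})x^i$. Its degree in $x$ is bounded
independently of $m$, because $A$ is bounded. The first factor is monic of degree
$c$ in $x$. Hence $\beta'\alpha'=(-1)^c$ for large $m$. Over $\{\lambda\neq0\}$, the
data are the product of the original data with $\mathbf A^m$, and the assertion
follows.
\end{proof}

We use the following terminology. A {\em triple} of dimension $m$ on a scheme $T$
is a complex $A$ with morphisms
\[
\Lambda\overset\varepsilon\longrightarrow A
\overset t\longrightarrow\omega_T\tw{-m}.
\]
If $A$ is supported on a closed subset $C$, then $t$ factors uniquely through
$\omega_C\tw{-m}$, and the triple has a {\em class} in $H_{2m}(C)$. Triples and
their classes have direct images by proper morphisms. A morphism of triples is a
morphism of complexes compatible with $\varepsilon$ and $t$ in the derived
category. If its source and its target are both supported on $C$, their classes
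in $H_{2m}(C)$ are equal. We omit the twists $\tw{\,\cdot\,}$ of $A$ when they are
determined by the context.

\section{Characteristic cycles}\label{scc}

\begin{df}
A {\em chart} over $X$ consists of the following data:

{\rm (1)} a smooth morphism $Q\to X$ of relative dimension $N$, and a divisor
$E=\bigcup E_i$ with simple normal crossings relatively to $X$;

{\rm (2)} a regular closed subscheme $\gamma\colon Y\to Q$ of dimension $d$, such
that $h\colon Y\to X$ is projective and each $Y_I=Y\cap E_I$ is regular of
codimension $\#I$ in $Y$, where $E_I=\bigcap_{i\in I}E_i$;

{\rm (3)} a section $w$ of a vector bundle on $Q$ with zero scheme $Y$.
\end{df}

The codimension of $Y$ is $c=n+N-d$. Every regular $Y$ projective over $X$, with a
simple normal crossing divisor $\bigcup Y_i$, underlies a chart. Indeed, embed $Y$
in a product of projective spaces over $X$ to which the line bundles $\cO(Y_i)$
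extend, and let $Q$ be the total space of their sum.

Let $\Sigma\subset T^*_YQ$ be the set of covectors lying in $T^*X+T^*_{E_I}Q$ for
some $I$. Under $T^*_YQ|_{Y_I}=T^*_{Y_I}E_I$, it is the union of the $T^*_{Y_I}X$.
Hence $\Sigma$ is closed, and the component in $T^*X$ defines a proper morphism
$\xi$ from $\Sigma$ onto an admissible subset.

A bounded constructible complex on $Y$ or on $Q$ is called {\em unipotent} if its
cohomology sheaves are locally constant on the strata of the divisor, and if their
monodromy groups on the strata of each strict localization are $\ell$-groups. We
write $\cF_Q$ for the pull-back of $\cF$ to $Q$.

\begin{lm}\label{lmext}
{\rm 1.} The restriction from unipotent germs along $Y\subset Q$ to unipotent
complexes on $Y$ is an equivalence. We denote its inverse by
$\cG\mapsto\tilde\cG$.

{\rm 2.} Let $\cF\in D(X)$, let $\cG\in D(Y)$ be unipotent, and set
$\cK=\cF_Q\otimes\tilde\cG$. Then $\DD\cG$ is unipotent and
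$\DD\cK=(\DD\cF)_Q\otimes\widetilde{\DD\cG}\tw{N-d}$. If $\cF$ is micro-supported on
$C$, then $\cK$ is micro-supported on
$C_E=\bigcup_I(C|_{E_I}+T^*_{E_I}Q)$.
\end{lm}

\begin{proof}
1. We may replace $Q$ and $Y$ by their strict localizations at a point of $Y$. A
finite $\Lambda$-module with an action of an $\ell$-group is a successive extension
of modules with trivial action. Hence the unipotent complexes form the
triangulated categories generated by the constant sheaves $M_{E_I}$ and $M_{Y_I}$
respectively, for finite $\Lambda$-modules $M$. By absolute purity, we have
\[
R\Hom(M_{E_I},M'_{E_J})=R\Hom(M,M')\tw{-\#(I\setminus J)}=R\Hom(M_{Y_I},M'_{Y_J}),
\]
compatibly with the restriction. Thus the restriction is an equivalence and
commutes with $\sHom(-,\Lambda)$. Since every stratum meets $Y$, the complexes
$\cG$ and $\tilde\cG$ have the same amplitude and the same tor-amplitude.

2. For $\cF'\in D(X)$, the morphism
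$\sHom(\tilde\cG,\Lambda)\otimes\cF'_Q\to\sHom(\tilde\cG,\cF'_Q)$ is an isomorphism.
Indeed, this holds for the generators $M_{E_I}$ by relative purity. Taking
$\cF'=\DD\cF$, we obtain the formula. The last assertion also reduces to the
generators, since $E_I$ is smooth over $X$ and closed in $Q$.
\end{proof}

\begin{lm}\label{lmalt}
Given finitely many objects of $D(X)$, there is a chart such that $h$ is
generically finite of degree prime to $\ell$ and their pull-backs are unipotent.
In particular, each $\cF\in D(X)$ is a retract of $h_*\DD\cG$ for a chart and a
unipotent $\cG\in D(Y)$.
\end{lm}

\begin{proof}
We may assume that $X$ is connected. Choose a finite filtration of $X$ by closed
subsets $X_i$ such that the cohomology sheaves are locally constant on each
$X_i-X_{i+1}$. The absolute integral closure of $X$ has algebraically closed
residue fields. By a limit argument, there is the normalization $X'$ of $X$ in a
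finite normal extension on which the sheaves are constant on the members of a
finite constructible partition. Let $X''$ be the quotient of $X'$ by an
$\ell$-Sylow subgroup of ${\rm Aut}(X'/X)$. Its degree over $X$ is prime to $\ell$,
and the monodromy at each of its points is an $\ell$-group.

Blow up $X''$ so that the inverse images of the $X_i\neq X$ become Cartier
divisors. By Gabber's theorem \cite[X, Theorems 2.1 and 2.4]{ILO}, there is a
regular projective alteration $Y$ of degree prime to $\ell$ on which these divisors
are unions of components of a simple normal crossing divisor. The pull-backs to
$Y$ are unipotent.

Now take $\cG=h^*\DD\cF$, so that $\DD\cG=h^!\cF$. Since $h^!\Lambda=\Lambda$, the
morphism (\ref{eqc}) gives $\cF\to h_*h^!\cF$. Its composition with the adjunction
$h_*h^!\cF\to\cF$ is the degree of $h$, which is invertible.
\end{proof}

Fix a chart, $\cF\in D(X)$ and a unipotent $\cG\in D(Y)$. A {\em pair of degree
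$r$} for $(\cF,\cG)$ consists of morphisms
\[
a\colon h_*\DD\cG\to\cF,\qquad b\colon\cF\to h_*\DD\cG\tw r.
\]
They are the same as pairings
\begin{equation}\label{eqpair}
h^*\DD\cF\otimes\DD\cG\to\omega_Y,\qquad h^*\cF\otimes\cG\to\omega_Y\tw r.
\end{equation}
Set $\cK=\cF_Q\otimes\tilde\cG$. By Lemma \ref{lmext}.2 and duality, the first
pairing is a section of $\gamma^!\cK\tw{N-d}$. The second is a morphism
$\gamma^*\cK\to\omega_Y\tw r$. With $q\colon V_Y\to T^*_YQ$ and
$\rho\colon T^*_YQ\to Y$ as in Section \ref{sloc}, we set
\[
\mu\cK=q_*\bigl((\Phi_w\cK)|_{V_Y}\bigr).
\]
The morphisms (\ref{eqfac}) induce
$\rho^*\gamma^!\cK\to\mu\cK\to\rho^*\gamma^*\cK$. Thus $a$ and $b$ make
$\mu\cK\tw{N-d}$ a triple of dimension $n-r$ on $T^*_YQ$. We multiply its morphism
$t$ by the sign $(-1)^{n+c}=(-1)^{N+d}$.

If $\cF$ is micro-supported on an admissible subset $C$, then Lemmas \ref{lmvan}
and \ref{lmext}.2 show that
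\begin{equation}\label{eqsupp}
{\rm supp}\,\mu\cK\subset\xi^{-1}(C)\subset\Sigma.
\end{equation}
We denote the direct image of the triple by $\xi$ by $\MM(\cF,\cG;a,b)$. It is
supported on $C$, and we regard it as a triple on any sufficiently large
admissible subset.

\begin{pr}\label{prsym}
{\rm 1.} For $u\colon\cF\to\cF'$, $a\colon h_*\DD\cG\to\cF$ and
$b\colon\cF'\to h_*\DD\cG\tw r$, there is a morphism of triples
\[
\MM(\cF,\cG;a,bu)\to\MM(\cF',\cG;ua,b).
\]

{\rm 2.} For $i=1,2$, let $\cG_i\in D(Y_i)$ be a unipotent complex on a chart over
$X$, and set $\cF_i=h_{i*}\cG_i$. For a pair $(a,b)$ for $(\cF_2,\cG_1)$, there is a
morphism of triples
\[
\MM(\cF_2,\cG_1;a,b)\to\MM(\cF_1,\cG_2;\DD a,\DD b).
\]
\end{pr}

\begin{proof}
1. The morphism is induced by $u\otimes1$.

2. Consider the closed subschemes
\[
Z=Y_1\times_XY_2\ \subset\ M_1=Q_1\times_XY_2,\ \ M_2=Y_1\times_XQ_2\ \subset\
M=Q_1\times_XQ_2
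\]
and the unipotent germ $\cK=\tilde\cG_1\boxtimes\tilde\cG_2$ along $Z$. The
immersions $M_i\to M$ are transversal to its strata. Set $N_i^*=T^*_{Y_i}Q_i$.
Restricting to the fibers over $Z$ before taking direct images, define
\[
A_i=q_{i*}\Phi_{w_i}(\cK|_{M_i})\ \text{ on }N^*_i\times_{Y_i}Z,\qquad
B=(q_1\times q_2)_*\Phi_{w_1-w_2}\cK\ \text{ on }N_1^*\times_XN_2^*.
\]

The morphisms $a$ and $b$ are pairings $\DD\cF_1\otimes\DD\cF_2\to\omega_X$ and
$\cF_1\otimes\cF_2\to\omega_X\tw r$, and $\DD a$ and $\DD b$ are the same pairings
with the factors exchanged. By the K\"unneth formula and adjunction, they amount to
morphisms
\[
\DD\cG_1\boxtimes\DD\cG_2\to\omega_Z,\qquad\cG_1\boxtimes\cG_2\to\omega_Z\tw r.
\]
Up to twist, $\DD\cG_1\boxtimes\DD\cG_2$ is the restriction to $Z$ of the dual of
each of $\cK$, $\cK|_{M_1}$ and $\cK|_{M_2}$, by Lemma \ref{lmext}.2. So the first
morphism defines a class with support in $Z$ for each of these three germs. The
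Gysin morphisms take the last two classes to the first one, because they are dual
to the restrictions. In this way we obtain triples $(A_i,\varepsilon_i,t_i)$ and
$(B,\varepsilon,t)$, with no sign inserted. By proper base change and the
projection formula, the direct images of $A_1$ and $A_2$ to $N_1^*$ and $N_2^*$
are the triples defining the two terms in the assertion, apart from the signs
$(-1)^{n+c_i}$.

By Lemma \ref{lmvan}, $B$ is supported on
\[
\Sigma_{12}=\{(\nu_1,\nu_2)\in\Sigma_1\times_X\Sigma_2\mid\xi(\nu_1)=\xi(\nu_2)\}.
\]
This is closed, and it is proper over each $\Sigma_i$ by Proposition \ref{prsch}.
Hence Proposition \ref{prKn} applies to
$V_1\times_XY_2\subset V_1\times_XQ_2$ with $g=w_1$ and $w=-w_2$. It also applies
with the two charts exchanged, since $\Phi_{-w_2}=\Phi_{w_2}$. In particular, $A_i$
is supported on the image of $\Sigma_{12}$. Take the direct images of all the
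complexes to an admissible subset containing $\xi(\Sigma_1)$ and $\xi(\Sigma_2)$.
We obtain morphisms $\alpha_i\colon A_i\to B$ and $\beta_i\colon B\to A_i$ with
\[
\beta_1\alpha_1=(-1)^{c_2},\qquad\beta_2\alpha_2=(-1)^{c_1},\qquad
\alpha_i\varepsilon_i=\varepsilon,\qquad t_i\beta_i=t.
\]
The third equality is the compatibility with the Gysin morphisms noted above. The
fourth holds because $\beta_i$ is the restriction followed by integration along
the fibers. Therefore $\theta=(-1)^{c_1}\beta_2\alpha_1$ satisfies
\[
\theta\varepsilon_1=(-1)^{c_1}\beta_2\alpha_2\varepsilon_2=\varepsilon_2,\qquad
(-1)^{c_2}t_2\theta=(-1)^{c_1+c_2}t_1\beta_1\alpha_1=(-1)^{c_1}t_1.
\]
This is the required morphism.
\end{proof}

\begin{thm}\label{thmCC}
Let $\cF\in D(X)$ be micro-supported on an admissible subset $C$ of dimension at
most $n$. Write an endomorphism $u$ of $\cF$ as $u=ab$, for a chart and a pair
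$(a,b)$ of degree $0$.

{\rm 1.} The class $\tau(u)\in H_{2n}(C)$ of $\MM(\cF,\cG;a,b)$ is a cycle depending
only on $u$. It is linear in $u$ and commutes with extension of the coefficient
ring.

{\rm 2.} We have $\tau(uv)=\tau(vu)$ for $u\colon\cF\to\cF'$ and
$v\colon\cF'\to\cF$. We have $\tau(\DD u)=\tau(u)$ for an endomorphism $u$.

{\rm 3.} The {\em characteristic cycle} $CC\cF=\tau(1_\cF)$ is additive in
distinguished triangles and satisfies $CC\,\DD\cF=CC\cF$. If $\cF$ is locally
constant, then $CC\cF=(-1)^n\rk\cF\cdot[T^*_XX]$.
\end{thm}

\begin{proof}
A factorization $u=ab$ exists by Lemma \ref{lmalt}. For admissible subsets
$C\subset C'$ of dimension at most $n$, the map $H_{2n}(C)\to H_{2n}(C')$ is
injective. By Theorem \ref{thmSS}, we may thus enlarge $C$ so that any finite set
of complexes is micro-supported on it.

1. Write $\cG_1=\cG$ and $\cF_1=h_{1*}\cG_1$. Independently of these, choose a second
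chart and a retraction $\cF\overset j\to\cF_2\overset\kappa\to\cF$ with
$\cF_2=h_{2*}\cG_2$. Proposition \ref{prsym} gives morphisms
\begin{align*}
\MM(\cF,\cG_1;a,b)&\to\MM(\cF_2,\cG_1;ja,b\kappa)
\to\MM(\cF_1,\cG_2;\DD(ja),\DD(b\kappa))\\
&\to\MM(\DD\cF_2,\cG_2;\DD(ju\kappa),1).
\end{align*}
The last triple depends only on $u$ and on the second chart with its retraction.
This proves the independence. It also shows the linearity, and the compatibility
with extension of coefficients is clear from the construction.

2. Write $v=ab$ with $a\colon h_*\DD\cG\to\cF$ and $b\colon\cF'\to h_*\DD\cG$. Then
$vu=a(bu)$ and $uv=(ua)b$, and we apply Proposition \ref{prsym}.1. The morphisms in
1 now give $\tau(u)=\tau(\DD(ju\kappa))=\tau(\DD u)$.

3. Regard a triangle $\cF'\to\cF\to\cF''$ as a filtration of $\cF$. Choose a chart as
in Lemma \ref{lmalt} for the duals of the three complexes. Give $\cG=h^*\DD\cF$ and
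$\cK=\cF_Q\otimes\tilde\cG$ the induced decreasing filtrations, so that
${\rm gr}^0\cK=\cK'\oplus\cK''$ is the sum of the germs for $\cF'$ and $\cF''$. For
the retraction of Lemma \ref{lmalt}, the pairings (\ref{eqpair}) are evaluation
morphisms, up to the unit $\deg h$. They are filtered, with $\omega_Y$ in
filtration degree $0$, and they induce those of $\cF'$ and $\cF''$ on the graded
pieces. Hence the section of $\gamma^!\cK$ lifts to $\gamma^!{\rm Fil}^0\cK$, and the
second pairing factors through ${\rm gr}^0$ on ${\rm Fil}^0$. We obtain morphisms of
triples
\[
\mu\cK\gets\mu\,{\rm Fil}^0\cK\to\mu\cK'\oplus\mu\cK'',
\]
all supported on $\xi^{-1}(C)$ for $C$ large enough. The additivity follows. For a
locally constant $\cF$, we use the chart $Q=Y=X$.
\end{proof}

By the proof of Theorem \ref{thmSS}, the components of $CC\cF$ are closures of
components of the singular support on $X_K$, and $n$-dimensional components of
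$SS(\cF\otimes\mathbf F)$.

Let $\cO$ be the ring of integers of a finite extension of $\mathbf Q_\ell$ and let
$\cF\in D^b_c(X,\cO)$. The complexes $\cF\otimes\cO/\ell^m$ are micro-supported on
the same $C$. Passing to the limit, we define $CC\cF$ and $\tau(u)$ as cycles with
coefficients in $\cO$. The formulas below hold for them, since they hold modulo
every $\ell^m$.

\section{Direct images and pull-backs}\label{sfun}

Let $C\subset T^*X$ be an admissible subset of dimension at most $n$.

First, let $h\colon W\to X$ be a $C$-transversal morphism, with $W$ regular of
dimension $m$. The image $h^\circ C\subset T^*W$ of $C\times_XW$ is admissible, and
$C\times_XW\to h^\circ C$ is proper. Indeed, if $C=\xi(T)$ and $Y'\to Y\times_XW$ is a
projective surjection with $Y'$ regular, the linear map
$T\times_YY'\to T^*_{Y'}W$ has trivial kernel and is therefore finite. We define
$h^!$ to be $(-1)^{n-m}$ times the composition
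\[
H_{2n}(C)\to H_{2m}(C\times_XW)\to H_{2m}(h^\circ C)
\]
of the Gysin pull-back by $h$ and the direct image.

Next, let $f\colon X\to X'$ be a projective morphism, with $X'$ regular of dimension
$n'$. Let $f_\circ C$ be the set of $\zeta\in T^*_{f(x)}X'$ such that
$df(\zeta)\in C_x$ for some $x$. Consider a chart $(Q',E',Y)$ over $X'$ with a
factorization $Y\to X\to X'$. Then $Q=Q'\times_{X'}X$ underlies a chart over $X$, and
we have a morphism
\[
\delta\colon T^*_YQ'\to T^*_YQ
\]
of vector bundles on $Y$. If $T=\xi^{-1}(C)\subset\Sigma$, then
$\delta^{-1}(T)\subset\Sigma'$ maps to $f_\circ C$. It maps onto $f_\circ C$ when $T$
maps onto $C$, so $f_\circ C$ is admissible.

\begin{lm}\label{lmpush}
There is a unique homomorphism $f_!\colon H_{2n}(C)\to H_{2n'}(f_\circ C)$ such that,
for all these charts,
\begin{equation}\label{eqpush}
f_!\,\xi_*=\xi'_*\,\delta^!\quad\text{on }H_{2n}(T).
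\end{equation}
If $f$ is smooth, it is the intersection with the $0$-section under
$C\to T^*(X/X')$, followed by the direct image.
\end{lm}

\begin{proof}
A horizontal $n$-dimensional component of $C$ is the closure of a conormal variety,
by generic smoothness. We use the constructions before Theorem \ref{thmSS}, with
alterations of degree prime to $\ell$. They show that the class of each
$n$-dimensional component is in the image of some $\xi_*$. This proves the
uniqueness. For the existence, we may assume that $f$ is smooth or is a closed
immersion.

If $f$ is smooth, $\delta$ is the inclusion of the kernel of a surjection
$T^*_YQ\to T^*(X/X')|_Y$. On $T$, this surjection factors through $C$, by
Proposition \ref{prsch}. Then (\ref{eqpush}) is the compatibility of the Gysin map
with proper direct image.

If $f$ is a closed immersion of codimension $r$, then $\dim f_\circ C\leqq n'$, and
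(\ref{eqpush}) can be checked over the generic points of the components of $C$. Over
the generic fiber, $\delta$ is the base change of the affine bundle
$T^*X'|_X\to T^*X$. Over the closed fiber, this holds up to the Frobenius of the
fibers, which has degree $p^r$. So we define $f_!$ as the flat pull-back of cycles,
multiplied by $p^r$ on the components in the Frobenius--Witt bundle.
\end{proof}

\begin{thm}\label{thmfun}
Let $\cF\in D(X)$ be micro-supported on $C$.

{\rm 1.} For a projective morphism $f\colon X\to X'$ of regular schemes, we have
\[
CCf_*\cF=f_!CC\cF\quad\text{in }H_{2n'}(f_\circ C).
\]

{\rm 2.} For a $C$-transversal morphism $h\colon W\to X$ of regular schemes, we have
\[
CCh^*\cF=h^!CC\cF\quad\text{in }H_{2m}(h^\circ C).
\]
\end{thm}

These are equalities of cycles if $\dim f_\circ C\leqq n'$ and
$\dim h^\circ C\leqq m$ respectively.

\begin{proof}
1. Choose $Y\to X$, $\cG$ and $(a,b)$ with $ab=1_\cF$. Choose a chart $(Q',E',Y,w')$
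over $X'$. On $Q=Q'\times_{X'}X$, take $w=w'+w''$, where $w''$ is a section of another
bundle with zero scheme $Y$. Then $V'\times_{X'}X\subset V$ and $w$ restricts to $w'$.

The germ $\cK'=(f_*\cF)_{Q'}\otimes\tilde\cG$ is the direct image of
$\cK=\cF_Q\otimes\tilde\cG$. The pair $(f_*a,f_*b)$ for $(f_*\cF,\cG)$ factors the
identity. The base change morphisms give
\begin{equation}\label{eqzig}
(\Phi_w\cK)|_{V'_Y}\to(\Phi_{w'}\cK)|_{V'_Y}\gets(\Phi_{w'}\cK')|_{V'_Y},
\end{equation}
where the middle term is formed on $V'\times_{X'}X$. The sections and the pairings
of the three terms all come from $a$ and $b$, and the sign $(-1)^{N+d}$ is the same
for the two charts. Thus, after applying $q'_*$, the morphisms (\ref{eqzig}) are
morphisms of triples on $T^*_YQ'$.

By Lemma \ref{lmvan}, the first two triples are supported on $\delta^{-1}(T)$. By
proper base change, the third is supported over $f_\circ C$. The class of the first
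is the image by $\delta^!$ of the class of $\mu\cK$, and the third defines
$CCf_*\cF$. The assertion follows from (\ref{eqpush}).

2. If $h$ is smooth, we take the base change of a chart. This proves the formula for
$\tau(u)$ as well. It remains to treat a closed immersion $i\colon W\to X$ of
codimension $r$. Set $\cF_W=i_*i^*\cF$, and let $e\colon\cF\to\cF_W$ and
$g\colon\cF_W\to\cF\tw r$ be the restriction and the Gysin morphism.

Choose a first chart and a pair $(a,b)$ for $(\cF,\cG_1)$ with $ab=1$. Choose a
second chart over $X$ such that $Y_2\to X$ factors through $W$, with a retraction
$\cF_W\overset j\to\cF_2=h_{2*}\cG_2\overset\kappa\to\cF_W$. Let $\MM_0$ be the
restriction over $W$ of $\MM(\cF,\cG_1;a,b)$, with its morphism $t$ composed with the
Gysin morphism. The morphism $e$ and Proposition \ref{prsym} give morphisms of
triples of dimension $n-r$
\begin{align*}
\MM_0&\to\MM(\cF_W,\cG_1;ea,bg)\to\MM(\cF_2,\cG_1;jea,bg\kappa)\\
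&\to\MM(\cF_1,\cG_2;\DD(jea),\DD(bg\kappa))
\to\MM(\DD\cF,\cG_2;\DD(je),\DD(g\kappa))=:\MM_2.
\end{align*}
The last one is induced by $\DD b\colon\cF_1\to\DD\cF$. Both $\MM_0$ and $\MM_2$ are
supported on $C\times_XW$. Hence the class of $\MM_2$ is the Gysin pull-back of
$CC\cF$.

Now drop the index $2$. The base change $Q_W$ is a chart over $W$, and
$(\DD j,\DD\kappa)$ is a pair over $W$ that factors the identity of
\[
\cF^\flat=\DD i^*\cF=i^!\DD\cF=i^*\DD\cF\tw{-r}.
\]
Let $\MM_W$ be its triple. The morphisms $\DD e$ and $\DD g$ are the Gysin morphism
and the restriction for $\DD\cF$. Take $w=w'+w''$, where $w'$ defines $Y$ in $Q$ and
$w''$ defines $W$ in $X$. We apply Proposition \ref{prKn} to
$V'_W\subset V'$, the function $w'$, the section $w''$ and the germ
$(\DD\cF)_Q\otimes\tilde\cG$ along $V'_Y$.

The immersion is $C_E$-transversal. The projection $T^*_YQ\to T^*_YQ_W$ has kernel
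$T^*_WX$, which meets $C$ only in $0$. Hence it is finite on $\xi^{-1}(C)$. The
set $T$ in Proposition \ref{prKn} is the base change of $\xi^{-1}(C)$ by
$V'_Y\to T^*_YQ_W$, so it is proper over $V'_Y$, and the proposition applies.

After direct image to $i^\circ C$, we obtain $\alpha\colon\MM_W\to\MM_2$ compatible
with $\varepsilon$ and $\beta\colon\MM_2\to\MM_W$ compatible with $t$. Since
$\beta\alpha=(-1)^r$, the class of $\MM_2$ maps to $(-1)^rCC\cF^\flat$. By duality,
$CC\cF^\flat=CCi^*\cF$, and the assertion follows.
\end{proof}

\section{Milnor formula}\label{smil}

We begin with curves. If the local ring of $X$ at a closed point $x$ is a discrete
valuation ring, the Artin conductor is
\[
a_x\cF=\rk\cF_{\bar\eta}-\rk\cF_{\bar x}+{\rm Sw}_x\cF_{\bar\eta}.
\]
The rank and the Swan conductor are computed after tensor product with $\mathbf F$,
and $\dt=\rk+{\rm Sw}$. We write $[T^*_xX]$ for the class of the conormal line of $x$.

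\begin{pr}\label{prcurve}
Assume that $n=1$ and $x$ is a closed point of $X_k$, or that $x$ is a closed point of
a smooth curve $X$ over $K$, so that $n=2$. Then the coefficient of $[T^*_xX]$ in
$CC\cF$ is $(-1)^na_x\cF$.
\end{pr}

\begin{proof}
Let $m(u)$ be the coefficient of $[T^*_xX]$ in $\tau(u)$. As $\tau$ commutes with
\'etale pull-back, $m$ is defined for endomorphisms of complexes on the strict
localization at $x$. By passing to the limit, we may allow any complete noetherian
local coefficient ring with finite residue field. The assertion holds for complexes
supported on $x$, by Theorem \ref{thmfun}.1. By additivity, it suffices to treat one
extension to $x$ of each representation $M$ of the inertia group $I$ on a finite free
module.

Suppose first that the coefficient ring is $\cO$ and that $I$ acts through a finite
quotient $\Gamma\neq1$. Let $h\colon Y\to X$ be the corresponding covering. Embed it in
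$Q=\mathbf A^1_X$ by a uniformizer $z$, and use this chart with $E$ empty. We compute
$m(\sigma)$ for $\sigma\in\Gamma$ acting on $h_*\cO$, with the pair $(\sigma,1)$.

On $Y\times_XQ=\mathbf A^1_Y$, the section $\varepsilon$ is given by the class of the
graph of $\sigma$, and $t$ is given by the restriction to the diagonal. If
$\sigma\neq1$, these meet only at the closed point $y$, with multiplicity
$i_\Gamma(\sigma)={\rm ord}(\sigma z-z)$. Before the sign $(-1)^{n+1}$ is inserted, the
class of the triple is therefore $i_\Gamma(\sigma)$ times the fiber of $T^*_YQ$ at $y$.
This fiber maps isomorphically to $T^*_xX$, since $z$ satisfies an Eisenstein
equation. Hence $m(\sigma)=(-1)^{n+1}i_\Gamma(\sigma)$.

The endomorphism $\sum_\sigma\sigma$ factors through the constant sheaf, so
$\sum_\sigma m(\sigma)=0$ by Theorem \ref{thmCC}. Thus $(-1)^nm$ is the Artin character
of $\Gamma$. By Theorem \ref{thmCC}.2, $m$ extends to a trace on the category of
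complexes up to isogeny. For $\cF=(h_*\cO\otimes M)^\Gamma$, we obtain
\[
m(1_\cF)=\frac1{\#\Gamma}\sum_{\sigma\in\Gamma}m(\sigma)\,{\rm Tr}(\sigma,M)
=(-1)^na_x\cF.
\]

We reduce the general case to this one. Since ${\rm cd}_\ell I\leqq1$, the framed
deformation ring of $M\otimes\mathbf F$ is a ring of formal power series over
$W(\mathbf F)$. An element of this ring is determined by its values in the rings
$\cO$, so we may assume that the coefficient ring is $\cO$. By additivity and
invariance under isogeny, we may assume that $M\otimes\bar{\mathbf Q}_\ell$ is
irreducible.

The group $I$ is an extension of $\mathbf Z_\ell$ by a group of order prime to $\ell$,
whose image is finite. By Schur's lemma, after enlarging $\cO$ we have
$M=M_0\otimes\chi$, where $M_0$ has finite image and $\chi$ is a character of
$\mathbf Z_\ell$. For the universal character, the value of $m$ on the extension by zero
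lies in $\cO[[\mathbf Z_\ell]]$. It takes the value $(-1)^n\dt M_0$ at every character of
finite order. Hence it equals this constant, and the assertion follows.
\end{proof}

Let $C\subset T^*X$ be admissible of dimension at most $n$. Its {\em characteristic
locus} is the closed subset
\[
Z_C=\{x\in X_k\mid d\pi(x)\in C\}.
\]
Let $Z$ be an open and closed subset of $Z_C$, proper over $k$. We define the
intersection number $(A,d\pi)_Z$ for $A\in H_{2n}(C)$.

Suppose first that $X$ is smooth over $S$. Intersecting $A$ with the $0$-section under
$C\to T^*(X/S)$, we obtain a class in $H_2$ of the zero locus. Outside the $0$-section
of $T^*X$, this locus consists of the non-zero multiples of $d\pi$ over $Z_C$. We take
the direct image in $T^*_sS-\{0\}$ of the part over $Z$, and we let $(A,d\pi)_Z$ be the
coefficient of $[T^*_sS]$. In general, we choose a closed immersion $i$ of $X$ into a
smooth $S$-scheme and set $(A,d\pi)_Z=(i_!A,d\pi)_Z$. This does not depend on $i$,
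because it is computed by the Gysin map $\delta^!$ of (\ref{eqpush}) for $X'=S$.

\begin{thm}\label{thmMil}
Let $\cF$ be an object of $D(X)$ or of $D^b_c(X,\cO)$, micro-supported on an
admissible subset $C$ of dimension at most $n$. Then the complex of vanishing cycles
$\phi\cF$ for $X\to S$ is supported on $Z_C$. For an open and closed subset
$Z\subset Z_C$ proper over $k$, we have
\begin{equation}\label{eqMil}
-\dt R\Gamma(Z,\phi\cF)=(CC\cF,d\pi)_Z.
\end{equation}
\end{thm}

\begin{proof}
We may assume that $\cF\in D(X)$. By Theorem \ref{thmfun}.1, we may assume that $X$ is
open in $\PP^N_S$. Extend $\cF$ by zero. Replace $C$ by the union of its closure and of
the part, over the boundary, of a subset given by Theorem \ref{thmSS}. Since $Z$ is
proper, it remains open and closed in $Z_C$. Thus we may assume that $X=\PP^N_S$. We
write $Z_C=Z\amalg Z'$ and $f\colon X\to S$.

Let $x\in X_k-Z_C$, and let $S'\to S$ be a finite extension of traits with uniformizer
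$\pi'$ and generic point $\eta'$. Lemma \ref{lmvan} applies to $X_{S'}\to X$ and $\pi'$
at $x$. It shows that $\cF_x\otimes R\Gamma(\eta',\Lambda)\to
R\Gamma(X_{(x)}\times_S\eta',\cF)$ is an isomorphism. Passing to the limit over $S'$, we
obtain $(\phi\cF)_x=0$.

Next we reduce to the case $R\Gamma(X,\cF)=0$. Let $j_r\colon\mathbf A^r_S\to X$ be the
cells of a complete flag, and set $\mathcal E_r=j_{r!}\Lambda$. We have
$R\Hom(\mathcal E_r,\mathcal E_r)=\Lambda$, and $R\Hom(\mathcal E_r,\mathcal E_{r'})=0$
for $r>r'$. For $r=N,\dots,0$ in turn, replace $\cF$ by the cone of
\[
R\Hom(\mathcal E_r,\cF)\otimes\mathcal E_r\to\cF.
\]
The result is right orthogonal to every $\mathcal E_r$, and hence to $\Lambda$. The
$\mathcal E_r$ have no vanishing cycles. They are micro-supported on the conormal
bundles of the flag, which do not meet $d\pi$. So we may add these bundles to $C$, and
neither side of (\ref{eqMil}) changes, by additivity.

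Now the stalk of $\cW=f_*\cF$ at $s$ is zero. With $j$ the inclusion of the generic
point of $S$, we have
\[
\cW=\cW_Z\oplus\cW_{Z'},\qquad\cW_Z=j_!R\Gamma(Z,\phi\cF),\quad
\cW_{Z'}=j_!R\Gamma(Z',\phi\cF).
\]
Let $e$ be the projector onto $\cW_Z$. Then $\tau(e)=CC\cW_Z$. By Proposition
\ref{prcurve}, the left hand side of (\ref{eqMil}) is the coefficient of $[T^*_sS]$ in
$\tau(e)$.

We use the notation of the proof of Theorem \ref{thmfun}.1, with $X'=S$. Let
$V^\circ\subset V'_Y$ be the complement of $q^{\prime-1}(0)$. On $V^\circ$, the middle
term of (\ref{eqzig}) is supported over $Z\amalg Z'$, by Lemma \ref{lmvan}. So it is a
direct sum $A_Z\oplus A_{Z'}$. Let $\varepsilon$ be the section of the last term of
(\ref{eqzig}). By (\ref{eqpush}), the $A_Z$-component of its image computes the right
hand side of (\ref{eqMil}). On the other hand, $\tau(e)$ is defined by the pair
$(e\circ f_*a,f_*b)$, so it is computed by the image of $e\varepsilon$. By the symmetry
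between $Z$ and $Z'$, it therefore suffices to show that the image of
$(1-e)\varepsilon$ in $A_Z$ is zero.

Set $O=X_k-Z'$. Let $\cW_O$ be the complex on $S$ with stalks $R\Gamma(O,\cF)$ and
$R\Gamma(O,\psi\cF)$. It is the direct image by $p_2$ of the nearby cycles $\Psi_f\cF$
on the vanishing topos $O\overset\gets\times_SS$; see \cite{Il}. For a constructible
complex $\cW'$ on $S$, we have
\[
R\Gamma(O,\sHom(f^*\cW',\cF)|_O)=R\Hom(p_2^*\cW',\Psi_f\cF|_O)=R\Hom(\cW',\cW_O).
\]
The first equality is checked on the strict localizations $X_{(x)}$, where it is the
adjunction for $X_{(x)}\to S$. Consequently, the germ along $O$ of $f^*\cW\to\cF$
factors through $f^*\cW_O$. Over $O$, the second morphism of (\ref{eqzig}) thus factors
through $\Phi_{w'}((\cW_O)_{Q'}\otimes\tilde\cG)$.

The canonical morphism $\cW_O\to j_!R\Gamma(O,\phi\cF)=\cW_Z$ has a constant complex as
its fiber. By (\ref{eqsupp}), it induces an isomorphism on
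$\Phi_{w'}((-)_{Q'}\otimes\tilde\cG)$ over $V^\circ$. The composition
$\cW_{Z'}\to\cW\to\cW_O\to\cW_Z$ is zero. Since $(1-e)\varepsilon$ comes from $\cW_{Z'}$,
its image vanishes on the part of $V^\circ$ over $O$. As $A_Z$ is supported on this
part, the proof is complete.
\end{proof}

\begin{cor}\label{corcond}
Let $\cF$ and $C$ be as in Theorem {\rm\ref{thmMil}}.

{\rm 1.} If $X$ is projective over $S$, we have
\[
\chi(X_{\bar K},\cF)-\chi(X_k,\cF)+{\rm Sw}_KR\Gamma(X_{\bar K},\cF)
=-(CC\cF,d\pi)_{Z_C}.
\]

{\rm 2.} If $h\colon S'\to X$ is a $C$-transversal morphism from a trait finite and flat
over $S$, with closed point $s'$, then $-a_{s'}h^*\cF$ is the coefficient of
$[T^*_{s'}S']$ in $h^!CC\cF$.
\end{cor}

\begin{proof}
1. The left hand side is $\dt R\Gamma(X_k,\phi\cF)$, and we apply Theorem \ref{thmMil}.

2. This follows from Theorem \ref{thmfun}.2 and Proposition \ref{prcurve}.
\end{proof}

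For example, let $\cF=\mathbf Z_\ell$ and let $X$ be flat over $S$. Then
$CC\cF=(-1)^n[T^*_XX]$, and $Z_C$ is the locus where $X\to S$ is not smooth. If $X$ is
closed in a smooth $S$-scheme $P$, then $([T^*_XX],d\pi)_Z$ is the degree of the
localized top Chern class of $\cO(-1)\to\Omega^1_{P/S}$ on the projectivized conormal
bundle. By the Whitney formula, this is the degree of the part on $Z$ of the localized
Chern class $c_n(\Omega^1_{X/S})$. For an isolated singular point, it is the Milnor
number. Thus Theorem \ref{thmMil} and Corollary \ref{corcond}.1 specialize to the
formulas of Deligne and Bloch.

\begin{cor}\label{corcomp}
If $X$ is smooth over $k$, then $CC\cF$ is the image of the characteristic cycle of
{\rm\cite{CC}}. For any $X$, the restriction of $CC\cF$ to the generic fiber is the image
of the negative of the characteristic cycle of $\cF|_{X_K}$.
\end{cor}

The sign comes from our convention for the dimension of a $K$-scheme.

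\begin{proof}
By Theorem \ref{thmfun}.2, we may assume that $X$ is smooth over $k$ or over $K$. Both
cycles are compatible with open and closed immersions. So we may assume that $X$ is a
projective space and that $\cF$ is the direct image of a complex by a Veronese embedding
of large degree.

Let $C_a$ be the irreducible components of the singular support. By
\cite[Theorems 1.7 and 3.2]{Be}, their projectivizations map generically radicially onto
distinct divisors $D_a$ in the dual projective space. Theorem \ref{thmfun} computes the
characteristic cycle of the Radon transform of $\cF$, and then of its restriction to a
general line. By Proposition \ref{prcurve}, the multiplicity of $C_a$ is therefore
determined by the Artin conductor of this restriction at a point of $D_a$. The factor
between them is, up to sign, the degree of $\PP(C_a)\to D_a$, which is $1$ or a power of
$p$. The cycle of \cite{CC} satisfies the same formulas, by \cite[Section 7]{CC}, apart
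from the sign $(-1)^n$ in Proposition \ref{prcurve} over $K$. Hence the multiplicities
agree.
\end{proof}

\end{document}
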